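\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Ch}{\mathcal{C}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title[A dichotomy for groups of positive deficiency]{A dichotomy for groups of positive deficiency}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a group of positive deficiency is either acylindrically hyperbolic or a generalised Baumslag--Solitar group. We determine exactly which of these groups have infinite dimensional second bounded cohomology, which are boundedly generated, and which virtually have a non-analytic pro-$p$ completion. On the way we prove that groups of geometric dimension two with vanishing second $\ell^2$-Betti number are locally indicable, and we deduce Bieri's conjecture on ascending HNN extensions of deficiency one.
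\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Many algebraic properties separate lattices in rank 1 Lie groups from irreducible lattices of higher rank. For example $SL_2(\Z)$ has an abundance of quasimorphisms and of finite index subgroups with large mod $p$ homology, and it is not boundedly generated, whereas $SL_3(\Z)$ behaves in the opposite way on each count. Farb, Lubotzky and Minsky \cite{flm} used properties of this kind to place mapping class groups on the rank 1 side. Button \cite{but} did the same for groups of positive deficiency, using the following notions.

\begin{defn}
A finitely presented group $G$ has {\bf rank 1 bounded cohomology behaviour} if $H^2_b(H,\R)$ is infinite dimensional for some finite index subgroup $H$.

It has {\bf rank 1 pro-$p$ behaviour} if for each prime $p$ there is a finite index subgroup $H$ whose pro-$p$ completion $H_{\hat p}$ is not $p$-adic analytic. It has {\bf rank 1 pro-prime behaviour} if this holds for at least one prime.
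\end{defn}

\begin{defn}
A group has {\bf positive deficiency} if it has a finite presentation with fewer relators than generators. A {\bf generalised Baumslag--Solitar group}, or {\bf GBS group}, is the fundamental group of a finite graph of infinite cyclic groups. The soluble GBS groups are $\Z$ and the groups $BS(1,n)=\langle a,t\,|\,tat^{-1}=a^n\rangle$ for $n\neq0$.
\end{defn}

The main theorem of \cite{but} is a trichotomy for a group $G$ of positive deficiency. Either $G$ is $\Z$ or $BS(1,n)$; or $G$ has at least one of rank 1 bounded cohomology behaviour and rank 1 pro-prime behaviour; or $G$ is a strictly ascending HNN extension of a finitely generated group not of type $FP_2$. Bieri \cite{bi} conjectured that the last case is empty.

There have been two recent advances. Nyberg-Brodda \cite{nb} showed that an ascending HNN extension of a finitely generated non-abelian free group virtually surjects to a non-elementary hyperbolic group. He deduced that non-amenable finitely generated subgroups of 1-relator groups are SQ-universal and have infinite dimensional second bounded cohomology. Fisher and Linton \cite{fl} showed that a deficiency one group satisfying the Atiyah conjecture is an ascending HNN extension of a free group whenever its Bieri--Neumann--Strebel invariant is non-empty.

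Our main result needs no such hypothesis and has a stronger conclusion. For deficiency at least two it is due to Osin \cite{os15}.

\begin{thm}\label{A} (see Theorem \ref{dich})
A group of positive deficiency is exactly one of the following:\\
$\bullet$ acylindrically hyperbolic;\\
$\bullet$ a generalised Baumslag--Solitar group.
\end{thm}

We can also say precisely when each of the rank 1 phenomena occurs.

\begin{thm}\label{B} (see Corollary \ref{bc} and Theorem \ref{prop})
Let $G$ have positive deficiency.\\
(i) Unless $G$ is $\Z$ or $BS(1,n)$, the space $H^2_b(G,\R)$ is infinite dimensional and $G$ is SQ-universal.\\
(ii) $G$ has rank 1 pro-$p$ behaviour if and only if it has rank 1 pro-prime behaviour, if and only if it has a finite quotient which is not metacyclic.
\end{thm}

The third case of the trichotomy is removed by the next theorem. Jaikin-Zapirain and Linton \cite[Theorem 3.11]{jl} proved its first part, for groups of cohomological dimension two, under the assumption of the strong Atiyah conjecture. In our setting that conjecture becomes a consequence.

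\begin{thm}\label{C} (see Theorems \ref{li} and \ref{bieri})\\
(i) A group $G$ of geometric dimension at most two with $b_2^{(2)}(G)=0$ is locally indicable.\\
(ii) (Bieri's conjecture) If a group of positive deficiency is an ascending HNN extension of a finitely generated group $A$, then $A$ is free.
\end{thm}

Theorem \ref{A} also holds for the non-trivial finitely generated subgroups of the groups in Theorem \ref{C}\,(i). Even for 1-relator groups it was not known, because of the strictly ascending HNN extensions of free groups; see \cite[Proposition 2.2]{nb}. The following answers Problems 8.1 and 8.2 of Minasyan and Osin \cite{mo}.

\begin{thm}\label{Dd} (see Theorems \ref{asc} and \ref{onerel})
Every strictly ascending HNN extension of a finitely generated non-abelian free group is acylindrically hyperbolic. A finitely generated subgroup of a 1-relator group is finite cyclic, infinite dihedral, GBS or acylindrically hyperbolic.
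\end{thm}

Recall that a group is {\bf boundedly generated} if it is a product of finitely many cyclic subgroups. We obtain an unconditional form of \cite[Corollary 6.4]{but}.

\begin{cor} (see Corollary \ref{bc})
The boundedly generated groups of positive deficiency are exactly $\Z$ and the groups $BS(1,n)$.
\end{cor}

In Section 2 we prove local indicability by a tower argument. In Section 3 we study how a finitely generated subgroup meets its distant conjugates, which gives Bieri's conjecture and settles the non-ascending HNN extensions. Section 4 treats strictly ascending HNN extensions of free groups, by building a hyperbolic graph from Mutanguha's expanding immersions. Section 5 is about pro-$p$ completions and is independent of the earlier sections. We assemble the dichotomy in Section 6 and turn to 1-relator groups in Section 7.

\section{Local indicability}

All groups and complexes are countable. Homology with local coefficients is always computed from finite chains. We refer to \cite{luck} for $\ell^2$-Betti numbers.

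\begin{defn}
Let $\V$ be the class of groups $G$ which have a classifying space of dimension at most two and satisfy $b_2^{(2)}(G)=0$.
\end{defn}

Groups in $\V$ are torsion free. The first lemma is standard.

\begin{lemma}\label{basic}
Let $X$ be a connected 2-complex with fundamental group $G$ and universal cover $\widetilde X$.\\
(i) $b_2^{(2)}(\widetilde X)=0$ if and only if $H_2(X;\ell^2G)=0$. In this case $X$ is aspherical and every subgroup of $G$ is in $\V$.\\
(ii) A group of positive deficiency with $b_1^{(2)}=0$ is in $\V$.
\end{lemma}
\begin{proof}
(i) For a finite subcomplex $Y$, the group $H_2(Y;\ell^2G)$ is the kernel of a map of finitely generated Hilbert $G$-modules, so it vanishes if and only if its dimension does. The union of these kernels is $H_2(X;\ell^2G)$ and the supremum of their dimensions is $b_2^{(2)}(\widetilde X)$. So both conditions say that $\widetilde X$ has no non-zero square summable 2-cycle supported on finitely many $G$-orbits of cells. This passes to subgroups, and it implies $H_2(\widetilde X)=0$.

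(ii) The group is infinite, so its presentation complex $X$ satisfies $0\geq\chi(X)=b_2^{(2)}(\widetilde X)$.
\end{proof}

A group is {\bf locally indicable} if each non-trivial finitely generated subgroup surjects to $\Z$. Towers of infinite cyclic covers go back to Howie \cite{how81}, and Wise \cite{wise} used towers to deduce local indicability from non-positive immersions. What we add is to keep the coefficient module $\ell^2G$ fixed all the way up the tower.

\begin{lemma}\label{cover}
Let $\mathcal L$ be a local coefficient system on a 2-complex $Y$ with $H_2(Y;\mathcal L)=0$. If $Y'$ is a subcomplex of an infinite cyclic cover $\widehat Y$ of $Y$, then $H_2(Y';\mathcal L)=0$ for the pulled back system.
\end{lemma}
\begin{proof}
There are no 3-cells, so it is enough to treat $\widehat Y$. Let $s$ generate the deck group. Chains on $\widehat Y$ are Laurent polynomials in $s$ whose coefficients are chains on $Y$, and projection to $Y$ sets $s=1$. A non-zero 2-cycle can be written as $(s-1)^kz$ with $z$ not divisible by $s-1$. As $s-1$ is injective on chains and commutes with the boundary map, $z$ is a cycle. It projects to a non-zero 2-cycle of $Y$, which is a contradiction.
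\end{proof}

\begin{thm}\label{li}
Every group in $\V$ is locally indicable.
\end{thm}
\begin{proof}
As $\V$ is closed under subgroups, suppose for a contradiction that $G\in\V$ is non-trivial and finitely generated with finite abelianisation. Then $G$ is infinite. Let $X$ be a simplicial classifying space of dimension at most two, so that $H_2(X;\ell^2G)=0$.

Keeping enough relators of $G$ to define its abelianisation gives a finitely presented group with finite abelianisation which surjects to $G$. So there is a finite connected simplicial 2-complex $Z$ with $H^1(Z;\Z)=0$, and a simplicial map $Z\to X$ which is surjective on fundamental groups.

Consider the factorisations $Z\to Y\to X$ of this map into simplicial maps, where $Z\to Y$ is surjective and $H_2(Y;\ell^2G)=0$, the coefficients being pulled back from $X$. The image of $Z$ in $X$ gives one. Since $Y$ has no more vertices than $Z$, we may choose $Y$ with as many vertices as possible.

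We claim that $H^1(Y;\Z)=0$. Otherwise $Y$ has a connected infinite cyclic cover $\widehat Y$, and $Z\to Y$ lifts to $\widehat Y$ because $H^1(Z;\Z)=0$. By Lemma \ref{cover} the image $Y'$ of the lift gives another factorisation. The simplicial map $Y'\to Y$ is surjective, and by maximality it is bijective on vertices, so it is an isomorphism. Its inverse is a section of $\widehat Y\to Y$, which is impossible. This proves the claim, and hence $\chi(Y)=1+b_2(Y)\geq1$.

Now let $c_i$ be the number of $i$-simplices of $Y$ and consider its chain complex
\[(\ell^2G)^{c_2}\xrightarrow{\ \partial_2\ }(\ell^2G)^{c_1}\xrightarrow{\ \partial_1\ }(\ell^2G)^{c_0}.\]
The map $\partial_2$ is injective. The $G$-cover of $Y$ is infinite, and it is connected because $\pi_1Y\to G$ is onto. It therefore has no non-zero square summable locally constant function, so $\partial_1$ has dense image. Taking von Neumann dimensions gives $c_2\leq c_1-c_0$. Thus $\chi(Y)\leq0$, a contradiction.
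\end{proof}

This makes two deep results available. Write $\D(G)$ for the division closure of $\Q G$ in the algebra of operators affiliated to the group von Neumann algebra. Automorphisms of $G$ extend to $\D(G)$.

\begin{cor}\label{tools}
Let $G\in\V$.\\
(i) $\D(G)$ is a division ring and $b_i^{(2)}(G)=\dim_{\D(G)}H_i(G;\D(G))$. For $K\leq G$, the multiplication map $\D(K)\otimes_{\Z K}\Z G\to\D(G)$ is injective.\\
(ii) Every finitely generated subgroup of $G$ has type $FP_2$.
\end{cor}
\begin{proof}
Locally indicable groups satisfy the strong Atiyah conjecture by \cite{jla}, and this gives the first sentence of (i); see \cite[Chapter 10]{luck}. The second is standard: after clearing denominators, elements supported on distinct cosets of $K$ are orthogonal in $\ell^2G$. Part (ii) is \cite[Theorem 3.10]{jl}, which applies to locally indicable groups of cohomological dimension two with $b_2^{(2)}=0$.
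\end{proof}

\section{Splittings over finitely generated subgroups}

We write an HNN extension as $G=\langle B,t\,|\,tCt^{-1}=C'\rangle$, where $C,C'\leq B$. It is {\bf ascending} if $C$ or $C'$ is $B$, and {\bf strictly ascending} if exactly one of them is. It comes with a surjection $\psi:G\to\Z$ which kills $B$ and sends $t$ to 1.

\begin{lemma}\label{far}
Let $G\in\V$, let $\psi:G\to\Z$ be a surjection with kernel $N$, and let $C\leq N$ be finitely generated. There is $m>0$ such that whenever $|\psi(g)|\geq m$:\\
(i) $C\cap gCg^{-1}$ is locally free;\\
(ii) if $b_1^{(2)}(N)=0$ then $C\cap gCg^{-1}$ is locally cyclic.
\end{lemma}
\begin{proof}
Let $X$ be a classifying space for $G$ of dimension at most two and put $\overline X=N\backslash\widetilde X$. The group $G$ acts on $\overline X$ through $\psi$. Write $\Ch_*$ for cellular chains and $\D=\D(N)$.

By Corollary \ref{tools}\,(ii) there is a projective $\Z C$-resolution $P_*$ of $\Z$ which is finitely generated in degrees at most two. Choose an augmentation preserving $C$-equivariant chain map $P_*\to\Ch_*(\widetilde X)$. Its image lies over a finite subcomplex $Y$ of $\overline X$.

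Let $K\leq C$, let $M$ be a right $K$-module and put $V=M\otimes_{\Z K}\Z N$. The map
\[M\otimes_{\Z K}P_*\longrightarrow M\otimes_{\Z K}\Ch_*(\widetilde X)=\Ch_*(\overline X;V)\]
induces an isomorphism $H_*(K;M)\cong H_*(\overline X;V)$. So every class in $H_*(\overline X;V)$ is represented by a cycle supported in $Y$. Translating the chain map by $g$ shows that the same is true of $gY$ when $K\leq gCg^{-1}$.

If $b_1^{(2)}(N)=0$ then $H_1(\overline X;\D)=0$. As the $\D$-valued 1-cycles of $Y$ form a finite dimensional space, they all bound in one finite subcomplex $Y'\supseteq Y$. Since conjugation by $g$ extends to $\D$, the $\D$-valued 1-cycles of $gY$ then bound in $gY'$. If $b_1^{(2)}(N)\neq0$, just put $Y'=Y$. Choose $m$ so that $Y'\cap gY'=\emptyset$ when $|\psi(g)|\geq m$. Fix such a $g$ and a finitely generated subgroup $K\leq C\cap gCg^{-1}$.

(i) A class in $H_2(\overline X;V)$ has only one representing cycle. This is supported both in $Y$ and in $gY$, so it is zero. Thus $H_2(K;M)=0$ for all $M$, which says that the augmentation ideal of $\Z K$ is flat. It is finitely presented by Corollary \ref{tools}\,(ii), so it is projective. Hence $K$ is free, by Stallings' theorem on groups of cohomological dimension one.

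(ii) Take $M=\D(K)$, so that $V$ is a submodule of $\D$ by Corollary \ref{tools}\,(i). Represent a class in $H_1(\overline X;V)$ by cycles $z$ in $Y$ and $z'$ in $gY$, and write $z-z'=\partial b$ with $b\in\Ch_2(\overline X;V)$. We also have $z=\partial c$ and $z'=\partial c'$ with $c\in\Ch_2(Y';\D)$ and $c'\in\Ch_2(gY';\D)$. Now $H_2(\overline X;\D)=0$ because $N\in\V$, so $b=c-c'$. The supports of $c$ and $c'$ are disjoint, so $c$ has coefficients in $V$ and our class is zero. Hence $b_1^{(2)}(K)=0$, and the free group $K$ is cyclic.
\end{proof}

\begin{thm}\label{bieri}
Suppose that $G$ has positive deficiency or lies in $\V$. If $G$ is an ascending HNN extension of a finitely generated group $A$, then $A$ is free.
\end{thm}
\begin{proof}
We may assume $tAt^{-1}\leq A$. If $A$ has $d$ generators then the index $k$ subgroup $\langle A,t^k\rangle$ has $d+1$ generators, so $k\,b_1^{(2)}(G)\leq d$ for all $k$. Thus $b_1^{(2)}(G)=0$, and $G\in\V$ in either case by Lemma \ref{basic}. By Lemma \ref{far}\,(i) the group $A\cap t^mAt^{-m}=t^mAt^{-m}$ is free for large $m$.
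\end{proof}

One could instead finish by combining Corollary \ref{tools}\,(ii) with \cite[Corollary 2.5]{gmsw}, along the lines of \cite[Section 5]{but}.

For non-ascending extensions we use the following two results.

\begin{thm}\label{quoted}
(i) (\cite[Corollary 2.3]{mo}) If $G=\langle B,t\,|\,tCt^{-1}=C'\rangle$ is not ascending and $C\cap gCg^{-1}$ is finite for some $g\in G$, then $G$ is acylindrically hyperbolic.\\
(ii) (\cite[Theorem C]{kro}) A finitely generated group of cohomological dimension at most two is a GBS group if it has an infinite cyclic subgroup which meets each of its conjugates non-trivially.
\end{thm}

In the next proof, Step 1 is a version of the argument used in \cite{os15} to prove Theorem \ref{A} for deficiency at least two. Step 2 uses the affine actions of Peterson and Thom \cite{pt}, and the argument with ends follows \cite[Lemma 2.1]{nb}.

\begin{thm}\label{nonasc}
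Let $G\in\V$ be a finitely generated non-ascending HNN extension $\langle B,t\,|\,tCt^{-1}=C'\rangle$ with $C$ finitely generated. Then $G$ is acylindrically hyperbolic or GBS.
\end{thm}
\begin{proof}
Let $N=\ker\psi$ and let $T$ be the Bass--Serre tree, with edge set $G/C$. By a segment we mean a finite geodesic in $T$ with at least one edge. The pointwise stabiliser $G_\sigma$ of a segment $\sigma$ is the intersection of two conjugates of $C$, and it lies in $N$.

\smallskip
{\it Step 1.} By Theorem \ref{quoted}\,(i) we may assume that $G_\sigma\neq1$ for every segment $\sigma$. This has the following consequence.

\smallskip
$(*)$ {\it Let $N\leq H\leq G$, let $\Omega$ be an $H$-set, and let $f:N\setminus\{1\}\to\Omega$ satisfy $f(axa^{-1})=af(x)$ for $a\in H$. Suppose that $\sigma$ is a segment of the axis of a hyperbolic element $h\in H$, and that $f$ has constant value $\omega$ on $G_\sigma\setminus\{1\}$. Then $H$ fixes $\omega$.}

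\smallskip
Indeed, suppose that $a,b\in H$ and that $a\sigma$ and $b\sigma$ lie in a common segment. Evaluating $f$ on a non-trivial element fixing that segment gives $a\omega=b\omega$. In particular $h\omega=\omega$. Given $a\in H$, choose $\epsilon=\pm1$ so that the ends $h^{\epsilon\infty}$ and $ah^{+\infty}$ of $T$ differ. The line joining them contains $h^{\epsilon n}\sigma$ and $ah^n\sigma$ for large $n$, so $\omega=a\omega$.

\smallskip
{\it Step 2: $b_1^{(2)}(N)=0$.} Let $\D=\D(N)$ and $\M=\D\otimes_{\Z N}I_N$, where $I_N$ is the augmentation ideal. The left $\D$-space $\M$ is spanned by the elements $\delta x=1\otimes(x-1)$ for $x\in N$, which satisfy $\delta(xy)=\delta x+x\,\delta y$. The kernel of the map $\M\to\D$, $\delta x\mapsto x-1$, is $H_1(N;\D)$.

The formula $x*\mu=x\mu-\delta x$ defines an action of $N$ on the set $\M$. Each $x\neq1$ has exactly one fixed point, namely $f(x)=(x-1)^{-1}\delta x$. Hence $f(axa^{-1})=a*f(x)$ for $a\in N$.

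Take $b\in B\setminus C'$ and $b'\in B\setminus C$. Then $h=btb't^{-1}$ is a hyperbolic element of $N$. Let $e$ be an edge of its axis, with stabiliser $G_e$ generated by $x_1,\ldots,x_k$. The $\D(G_e)$-span $U$ of $\delta x_1,\ldots,\delta x_k$ has dimension at most $k$ and contains $f(x)$ for all $x\in G_e\setminus\{1\}$.

Let $\sigma$ be the segment from $e$ to $h^ke$. Take $x,y\in G_\sigma\setminus\{1\}$ and put $v=f(x)-f(y)$. For $0\leq i\leq k$ we have
\[h^{-i}v=f(h^{-i}xh^i)-f(h^{-i}yh^i)\in U.\]
So there are $u_0,\ldots,u_k\in\D(G_e)$, not all zero, with $(\sum_i u_ih^{-i})v=0$. The cosets $G_eh^{-i}$ are distinct, so $\sum_iu_ih^{-i}$ is a non-zero element of the division ring $\D$ by Corollary \ref{tools}\,(i). Thus $v=0$.

By $(*)$ with $H=N$, some $\omega\in\M$ is fixed by $N$. Then $\delta x=(x-1)\omega$ for all $x\in N$, so $\M=\D\omega$. The non-zero map $\M\to\D$ is therefore injective and $H_1(N;\D)=0$.

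\smallskip
{\it Step 3.} By Step 2 and Lemma \ref{far}\,(ii), the group $C\cap t^mCt^{-m}$ is locally cyclic for some $m>0$. It is the stabiliser of a segment of the axis of $t$. Apply $(*)$ with $H=G$, taking $\Omega$ to be the set of commensurability classes of infinite cyclic subgroups of $G$ and $f(x)$ to be the class of $\langle x\rangle$. We find that some class is fixed by $G$, so $G$ is GBS by Theorem \ref{quoted}\,(ii).
\end{proof}

\section{Strictly ascending HNN extensions}

Throughout this section $F$ is a free group of finite rank at least two, $\phi:F\to F$ is injective but not surjective, and
\[G=\langle F,t\,|\,txt^{-1}=\phi(x)\mbox{ for }x\in F\rangle.\]
As before $N=\bigcup_k t^{-k}Ft^k$ is the kernel of $\psi:G\to\Z$. The Bass--Serre tree has a fixed end, so we need a different space. Our starting point is Mutanguha's structure theorem.

\begin{thm}\label{mut} (\cite{mut})
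There is a minimal action of $F$, with trivial edge stabilisers, on a simplicial tree $T$ which is not a point, and an injective map $f:T\to T$ with the following properties. It sends vertices to vertices and edges to edge paths, it satisfies $f(xv)=\phi(x)f(v)$ for $x\in F$ and $v\in T$, and for every edge $e$ the length of $f^n(e)$ is unbounded.
\end{thm}

Let $a_{ij}$ be the number of edges in the $j$th orbit which are crossed by the image of an edge in the $i$th orbit. All row sums of some power of $(a_{ij})$ are at least 2, so this matrix has spectral radius $\lambda>1$. Assign lengths to the edges using a non-negative eigenvector for $\lambda$, collapse the edges of length zero, and make $f$ linear on edges. We may then assume that $T$ is a metric tree and that $f$ multiplies all distances by $\lambda$. The action is still minimal with trivial edge stabilisers and no global fixed point. Let $r$ be the number of orbits of edges.

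Form the direct limit $\T=\bigcup_{k\geq0}t^{-k}T$. Here $t^{-k}T$ is a copy of $T$ scaled by $\lambda^{-k}$, and $t^{-k}v$ is identified with $t^{-k-1}f(v)$. This is an $\R$-tree, whose metric we call $d$. The group $G$ acts on $\T$, with $t$ extending $f$ and with $x\cdot t^{-k}v=t^{-k}\phi^k(x)v$ for $x\in F$. An element $h\in G$ multiplies distances by $\lambda^{\psi(h)}$.

Thus $N$ acts by isometries. No non-trivial element of $N$ fixes a non-degenerate arc, since for large $k$ the element lies in $t^{-k}Ft^k$ and the arc lies in $t^{-k}T$. In particular the stabiliser in $N$ of a line acts faithfully on it, and by translations because $N$ is torsion free.

By an {\bf axis} we mean the axis $L_x$ of a hyperbolic element $x\in N$. We write $\|x\|$ for translation length and $|\cdot|$ for the length of an interval. For hyperbolic $x,y\in N$ we have
\begin{equation}\label{overlap}
|L_x\cap L_y|>\|x\|+\|y\|\quad\Longrightarrow\quad L_x=L_y,
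\end{equation}
because a commutator of $x$ and $y^{\pm1}$ then fixes an arc, so that $x$ and $y$ commute.

A {\bf tile of level $k$} is an arc $he$, where $e$ is an edge of $T$ and $\psi(h)=k$. The tiles of level $k$ form at most $r$ orbits under $N$, and their lengths are $\lambda^k$ times the edge lengths of $T$. Each is a concatenation of tiles of level $k-1$, as $he=ht^{-1}f(e)$. Every arc in $\T$ is covered by finitely many tiles.

\begin{lemma}\label{marker}
There is a hyperbolic element $g\in F$, with axis $L$, such that:\\
(i) some arc $u\subset L$ is contained in no tile;\\
(ii) the stabiliser of $L$ in $G$ lies in $N$ and acts on $L$ as a discrete group of translations.
\end{lemma}
\begin{proof}
For an axis $L$ put
\[o(L)=\sup\{|L\cap nL|:n\in N,\ nL\neq L\}.\]
This depends only on the $N$-orbit of $L$. By (\ref{overlap}) it is at most $2\|x\|$ for every $x\in N$ with axis $L$.

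Take a hyperbolic element $a\in F$. As $F$ is non-abelian it does not preserve $L_a$, so some conjugate $a'$ of $a$ in $F$ has a different axis. By (\ref{overlap}) the two axes have bounded intersection. Conjugating $a$ by a large power of $a'$ gives $b\in F$ with $L_b\cap L_a=\emptyset$. For $s\geq2$ the element $a^sb$ is hyperbolic, and its axis $L_s$ meets $L_a$ in an arc of length $s\|a\|$ (see \cite[Section 1]{cm}). Hence $aL_s\neq L_s$ and $o(L_s)\geq(s-1)\|a\|>0$. As each $o(L_s)$ is finite, the $L_s$ lie in infinitely many $N$-orbits.

On the other hand, at most $r$ orbits of axes contain tiles of every level. For suppose that $L_{x_0},\ldots,L_{x_r}$ all do. Choose a level at which all tiles are longer than $2\max_i\|x_i\|$. Two of these axes contain tiles of that level in the same $N$-orbit, so by (\ref{overlap}) the two axes are in the same $N$-orbit.

We can therefore choose $g=a^sb$ and $k$ so that $L=L_s$ contains no tile of level $k$, and hence none of higher level. Let $D$ be the greatest length of a tile of level $k$. Tiles of lower level are shorter than $D$, and in a tile of higher level every subarc longer than $2D$ contains a tile of level $k$. So no tile meets $L$ in length more than $2D$, and any arc $u\subset L$ of length $3D$ satisfies (i).

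The line $L$ contains an edge $e$ of $T$. If $hL=L$ with $\psi(h)\neq0$, then $L$ contains the tiles $h^je$ for all $j\in\Z$, which is impossible. So the stabiliser of $L$ lies in $N$. Its non-trivial elements translate by at least $o(L)/2>0$, which gives (ii).
\end{proof}

A loxodromic isometry $g$ of a hyperbolic graph with metric $\rho$ is a {\bf WPD element} of $G$ if, for some vertex $x$ and every $R>0$, there is $n$ such that only finitely many $h\in G$ satisfy
\begin{equation}\label{wpd}
\rho(x,hx)\leq R\quad\mbox{and}\quad\rho(g^nx,hg^nx)\leq R.
\end{equation}
A group which is not virtually cyclic and has such an element is acylindrically hyperbolic, by \cite[Theorem 1.2]{os16}. The graph below records only long overlaps with translates of $L$, in the spirit of the projection complexes of \cite{bbf}, but its properties can be checked by hand.

\begin{thm}\label{asc}
The group $G$ is acylindrically hyperbolic.
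\end{thm}
\begin{proof}
Take $g$, $L$ and $u$ from Lemma \ref{marker}. Call an arc of $\T$ {\bf clean} if it contains no $G$-translate of $u$. Subarcs and translates of clean arcs are clean, and all tiles are clean. Define a graph whose vertices are the points of $\T$, with distinct points $x,y$ adjacent when $[x,y]$ is clean. This graph is connected and $G$ acts on it. Let $\rho$ be its metric.

\smallskip
{\it Hyperbolicity.} If $x=x_0,\ldots,x_n=y$ is a path in the graph then each $z\in[x,y]$ lies in some $[x_i,x_{i+1}]$. Hence
\begin{equation}\label{additive}
\rho(x,z)+\rho(z,y)\leq\rho(x,y)+1\quad\mbox{for }z\in[x,y].
\end{equation}
Let $m(w,x,y)$ denote the median in $\T$. By (\ref{additive}) and the triangle inequality, the Gromov product $(x|y)_w$ for $\rho$ is within 1 of $\rho(w,m(w,x,y))$. For any $z$, one of $m(w,x,z)$ and $m(w,y,z)$ lies on $[w,m(w,x,y)]$. Using (\ref{additive}) again gives
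\[(x|y)_w\geq\min\{(x|z)_w,(y|z)_w\}-3,\]
so the graph is hyperbolic.

\smallskip
{\it The element $g$ is loxodromic.} Let $\pi:\T\to L$ be the nearest point projection. If $\pi x\neq\pi y$ then $[\pi x,\pi y]=[x,y]\cap L$. Every subarc of $L$ of length $c=|u|+\|g\|$ contains some $g^iu$, so
\begin{equation}\label{proj}
d(\pi x,\pi y)\leq c\,\rho(x,y)\quad\mbox{for all }x,y\in\T.
\end{equation}
Thus $\rho(x,g^nx)\geq n\|g\|/c$ for $x\in L$.

\smallskip
{\it The element $g$ is WPD.} Fix $x\in L$ and $R>0$, and choose $n$ so that $\ell=n\|g\|-2cR$ exceeds $2\|g\|$. Suppose that $h$ satisfies (\ref{wpd}). By (\ref{proj}) the projections of $hx$ and $hg^nx$ to $L$ are at least $\ell$ apart, so $|L\cap hL|\geq\ell$. Now $h^{-1}$ also satisfies (\ref{wpd}), so $|L\cap h^{-1}L|\geq\ell$, and applying $h$ gives $|L\cap hL|\geq\lambda^{\psi(h)}\ell$.

The line $hL$ is the axis of $hgh^{-1}\in N$, whose translation length is $\lambda^{\psi(h)}\|g\|$. We have just shown that
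\[|L\cap hL|>2\max\{\|g\|,\|hgh^{-1}\|\},\]
so $hL=L$ by (\ref{overlap}). Also $d(x,hx)\leq cR$ by (\ref{proj}). By Lemma \ref{marker}\,(ii) there are only finitely many such $h$. Finally, $G$ is not virtually cyclic as it contains $F$.
\end{proof}

\section{Finite quotients and pro-$p$ completions}

Write $d_p(H)=\dim H_1(H;\F_p)$. A group is {\bf large} if a finite index subgroup surjects to a non-abelian free group. The link with pro-$p$ completions is the following argument of Lubotzky \cite{lub}, as used in \cite[Section 3]{but}.

\begin{lemma}\label{gs}
If $H$ has positive deficiency and $d_p(H)\geq3$ then $H_{\hat p}$ is not $p$-adic analytic.
\end{lemma}
\begin{proof}
The group $H_{\hat p}$ has a minimal pro-$p$ presentation with $d=d_p(H)$ generators and at most $d-1<d^2/4$ relators. This violates the Golod--Shafarevich inequality, which holds for $p$-adic analytic pro-$p$ groups with $d\geq2$.
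\end{proof}

Let $G$ have positive deficiency. Fix a surjection $\psi:G\to\Z$ with kernel $N$. Adding trivial relators if necessary and applying Nielsen moves, we can write
\[G=\langle t,x_1,\ldots,x_n\,|\,r_1,\ldots,r_n\rangle\quad\mbox{with }\psi(t)=1\mbox{ and }\psi(x_i)=0.\]
Let $\Lambda=\Z[t^{\pm1}]$. Then $A=N/N'$ is the $\Lambda$-module $\Lambda^n/\Lambda^nJ_0$, where $J_0(t)$ is the image of the square Fox matrix $(\partial r_j/\partial x_i)$. Finite index subgroups $H$ of $G$ also have positive deficiency, so all of this applies to the abelianisation $A_H$ of $H\cap N$.

A theorem of Howie \cite{how98} (see also \cite[Section 2]{but08}) says that $G$ is large if $\det J_0$ vanishes modulo some prime. {\it Until Theorem \ref{prop} we assume that $G$ is not large.} Then $J_0$ is injective modulo every prime. It follows that $A$ is torsion free of finite rank, and so is each $A_H$.

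The next proposition is related to Button's result \cite{but10} that a 2-generator 1-relator group of height 1 is large or has only metacyclic finite images.

\begin{prop}\label{meta}
If $A_H$ has rank at most one for every finite index subgroup $H$, then every finite quotient of $G$ is metacyclic.
\end{prop}
\begin{proof}
Let $H$ be normal of finite index and put $M=H\cap N$. It is enough to show that $N/M$ is cyclic, so assume $M\neq N$. If $M\leq L\leq N$ then $L=LH\cap N$, so $L/L'$ is torsion free of rank at most one.

Take $x\in N\setminus M$ and $L=\langle x,M\rangle$. Then $L/L'$ is non-trivial, so it has rank one. But $H_1(L;\Q)$ is the space of $x$-coinvariants of $H_1(M;\Q)$, which has dimension at most one. So $x$ acts trivially on $H_1(M;\Q)$, and hence on its subgroup $M/M'$. Therefore $L/M'$ is abelian, so it equals $L/L'$ and is torsion free.

As $x$ was arbitrary, $N/M'$ is torsion free and its centre has finite index. By Schur's theorem its commutator subgroup is finite, hence trivial. So $N/M'=A$ is locally cyclic, and its finite quotient $N/M$ is cyclic.
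\end{proof}

Now fix a prime $p$. For a power $q>1$ of $p$, let
\[A_q=A/(t-q)A=\Z[1/p]^n/\Z[1/p]^nJ_0(q).\]
For large $q$ we have $\det J_0(q)\neq0$, so $A_q$ is finite of order prime to $p$. The characters of these groups are an abelian analogue of the quasi-fixed points of Borisov and Sapir \cite{bs}.

\begin{lemma}\label{sep}
Every finite subset of $A$ injects into $A_q$ for all large $q$.
\end{lemma}
\begin{proof}
Let $v\in\Lambda^n$ represent a non-zero element of $A$. As $A$ is torsion free, some coordinate $w\in\Q(t)$ of $vJ_0^{-1}$ is not in $\Q[t^{\pm1}]$. By partial fractions, a positive integer multiple of $w$ has the form $P+Q_1/Q_2$, where $P\in\Lambda$ and $Q_1,Q_2$ are non-zero integer polynomials with $\deg Q_1<\deg Q_2$ and $Q_2(0)\neq0$.

If $q$ is large and $v$ dies in $A_q$, then $w(q)\in\Z[1/p]$ and so $Q_1(q)/Q_2(q)\in\Z[1/p]$. For large $q$ the $p$-adic valuations of $Q_2(q)$ and $Q_2(0)$ agree, so $Q_2(0)Q_1(q)/Q_2(q)$ is then an integer. But for large $q$ this number is non-zero and has modulus less than 1. So $v$ survives, and we apply this to the differences of elements of our finite set.
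\end{proof}

\begin{prop}\label{allp}
If $A$ has rank at least two then $G$ has a finite index subgroup $H$ with $d_p(H)\geq3$.
\end{prop}
\begin{proof}
Write $A$ multiplicatively. The group algebra $R=\F_pA$ is a commutative domain. Let $K$ be its field of fractions, $\mathfrak m$ its augmentation ideal and $S$ its localisation at $\mathfrak m$. Conjugation by $t$ induces an automorphism $\tau$ of $R$, and $\F_p[G/N']$ is the skew Laurent ring $E=R[t^{\pm1};\tau]$.

Put $\M=R\otimes_{\Z N}I_N$ and $\delta x=1\otimes(x-1)$, and let $\partial:\M\to\mathfrak m$ send $\delta x$ to $x-1$. The group $N$ has generators $t^kx_it^{-k}$ and relators $t^kr_jt^{-k}$. So by Fox calculus $\M$ is the cokernel of the map $J:E^n\to E^n$ given by the Fox matrix. In particular $\M$ is a left $E$-module generated by the $\delta x_i$.

\smallskip
{\it Step 1: $K\otimes_R\M$ has finite dimension at least two.} The reduction of $J$ modulo $\mathfrak m$ is $J_0$ modulo $p$, which is injective. As $S$ is local, the map $S\otimes J$ of free $S$-modules is split injective on the span of any finite set of basis vectors. So it is injective, and its cokernel $\M_S=S\otimes_R\M$ is a direct limit of projective $S$-modules. Thus $\M_S$ is flat over $R$, and in particular it embeds in $K\otimes_R\M$. Also $J$ is an injective square matrix over the principal ideal domain $K[t^{\pm1};\tau]$, so its cokernel $K\otimes_R\M$ is finite dimensional over $K$.

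Suppose that the dimension is at most one. Then the non-zero map $\partial$ is injective on $K\otimes_R\M$, and hence on $\M_S$. Take $a,b\in N$ whose images generate a copy of $\Z^2$ in $A$. We get $(b-1)\delta a=(a-1)\delta b$ in $\M_S$. The Koszul complex $0\to R\to R^2\to R$ of $(a-1,b-1)$ is exact, because $R$ is free over $\F_p[a^{\pm1},b^{\pm1}]$. It remains exact on tensoring with the flat module $\M_S$. So $\delta a=(a-1)\mu$ for some $\mu\in\M_S$. Applying $\partial$ gives $\partial\mu=1$, whereas $\partial\M_S\subseteq\mathfrak mS$. This is a contradiction.

\smallskip
{\it Step 2: specialisation.} Choose a basis $\mu_1,\ldots,\mu_r$ of $K\otimes_R\M$ in the image of $\M$. Let $f\in R\setminus\{0\}$ be a common denominator for the coordinates of the $t^{\pm1}\mu_j$ and the $\delta x_i$. Let $R'\subseteq K$ be obtained from $R$ by inverting $\tau^i(f)$ for all $i\in\Z$. The $R'$-span of the $\mu_j$ is invariant under $t^{\pm1}$ and contains the $\delta x_i$, so it contains the image of $\M$. Hence $R'\otimes_R\M$ surjects to $(R')^r$.

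Let $\Bbbk$ be an algebraic closure of $\F_p$ and let $\xi:A_q\to\Bbbk^\times$ be a character, extended linearly to a ring homomorphism $R\to\Bbbk$. We have $\xi(\tau a)=\xi(a)^q$ for $a\in A$. As the coefficients lie in $\F_p$, the same identity holds for all elements of $R$. So if $\xi(f)\neq0$ then $\xi(\tau^if)\neq0$ for all $i$, and $\xi$ extends to $R'$. In that case $\Bbbk_\xi\otimes_R\M$ has dimension at least $r\geq2$, so
\[H_1(N;\Bbbk_\xi)=\ker(\Bbbk_\xi\otimes_R\M\to\Bbbk)\neq0.\]

Pick $a\in A\setminus\{1\}$. The elements $f$ and $af$ of $R$ are linearly independent over $\F_p$. By Lemma \ref{sep} we can choose a large $q$ for which they stay independent in $\F_pA_q$, and so in $\Bbbk A_q\cong\prod_\xi\Bbbk$. Thus $f$ generates an ideal of dimension at least two in this product, which means that $\xi(f)\neq0$ for at least two characters $\xi$.

\smallskip
{\it Step 3.} The kernel $M$ of $N\to A_q$ is normal in $G$, and
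\[H_1(M;\Bbbk)=\bigoplus_\xi H_1(N;\Bbbk_\xi)\]
has dimension at least two. The group $H_1(M;\F_p)$ is finite, because $M/M'=A_{M\langle t\rangle}$ is torsion free of finite rank. So $t^s$ acts trivially on it for some $s>0$, and $H=M\rtimes\langle t^s\rangle$ has $d_p(H)\geq3$.
\end{proof}

\begin{thm}\label{prop}
For a group $G$ of positive deficiency the following are equivalent:\\
(i) $G$ has rank 1 pro-$p$ behaviour;\\
(ii) $G$ has rank 1 pro-prime behaviour;\\
(iii) some finite quotient of $G$ is not metacyclic.
\end{thm}
\begin{proof}
Clearly (i) implies (ii). Suppose that (iii) fails. Subgroups and quotients of metacyclic groups are metacyclic, so all finite quotients of all finite index subgroups $H$ are metacyclic. Then $H_{\hat p}$ has Pr\"ufer rank at most two, so it is $p$-adic analytic by \cite{ddms}, and (ii) fails.

Now assume (iii) and let $p$ be any prime. By Lemma \ref{gs} it suffices to find a finite index subgroup with $d_p\geq3$. This is clear if $G$ is large. Otherwise Proposition \ref{meta} gives a finite index subgroup $H$ for which $A_H$ has rank at least two, and we apply Proposition \ref{allp} to $H$.
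\end{proof}

In particular a residually finite group of positive deficiency has rank 1 pro-$p$ behaviour unless it is metabelian. By \cite{bs} this covers every ascending HNN extension of a finitely generated non-abelian free group, including the hyperbolic ones left open at the end of \cite[Section 5]{but}. We do not decide whether the conditions of Theorem \ref{prop} force $G$ to be large.

\section{Bounded cohomology and bounded generation}

We can now prove the dichotomy.

\begin{thm}\label{dich}
Let $G$ be a group of positive deficiency, or a non-trivial finitely generated subgroup of a group in $\V$. Then $G$ is either acylindrically hyperbolic or a GBS group, but not both.
\end{thm}
\begin{proof}
No GBS group is acylindrically hyperbolic; see \cite[Theorem 2.9]{but}. By \cite[Theorem 1.1]{os15}, a finitely presented group which surjects to $\Z$ and has $b_1^{(2)}>0$ is acylindrically hyperbolic. So by Lemma \ref{basic} we may assume that $G\in\V$.

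By Theorem \ref{li} and Corollary \ref{tools}, $G$ surjects to $\Z$ and has type $FP_2$. By the theorem of Bieri and Strebel \cite{bstr}, such a group is an HNN extension with finitely generated base and associated subgroups. If the extension is not ascending then we apply Theorem \ref{nonasc}.

Otherwise the base is a free group $F$ of finite rank, by Theorem \ref{bieri}. If $F$ is cyclic then $G$ is $\Z$ or $BS(1,n)$, so suppose that it is not. If the extension is strictly ascending then we apply Theorem \ref{asc}.

This leaves $G=F\rtimes_\phi\Z$. If $\phi$ has infinite order in $\mathrm{Out}(F)$ then $G$ is acylindrically hyperbolic by \cite[Corollary 1.5]{gh}. If it has finite order then the centraliser of $F$ is an infinite cyclic normal subgroup, and $G$ is GBS by Theorem \ref{quoted}\,(ii).
\end{proof}

Recall that $G$ is {\bf SQ-universal} if every countable group embeds in a quotient of $G$.

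\begin{cor}\label{bc}
Let $G$ be as in Theorem \ref{dich}. Then\\
$\bullet$ either $G$ is $\Z$ or $BS(1,n)$, so it is soluble and boundedly generated, and all its subgroups have trivial second bounded cohomology;\\
$\bullet$ or $G$ is SQ-universal, has an infinite dimensional space of homogeneous quasimorphisms and infinite dimensional $H^2_b(G,\R)$, and is not boundedly generated.
\end{cor}
\begin{proof}
The groups in the first case are amenable, and $BS(1,n)=\langle t\rangle\langle a\rangle\langle t\rangle$. An acylindrically hyperbolic group is SQ-universal and has an infinite dimensional space of homogeneous quasimorphisms; see \cite[Section 8]{os16}. A non-soluble GBS group is SQ-universal by \cite[Theorem 3.2]{bk}. It has infinite dimensional second bounded cohomology by \cite[Theorem 2.9]{but}, and as it is finitely presented it has an infinite dimensional space of homogeneous quasimorphisms.

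For finitely generated $G$ this space embeds in $H^2_b(G,\R)$ modulo the finite dimensional space of homomorphisms. Finally, if $G$ is a product of $k$ cyclic subgroups then a homogeneous quasimorphism vanishing on their generators is bounded, hence zero. So in that case the space has dimension at most $k$.
\end{proof}

Amenable groups have $b_2^{(2)}=0$. So a non-trivial finitely generated amenable group of geometric dimension at most two is $\Z$ or $BS(1,n)$. Our proof of Theorem \ref{li} uses a 2-dimensional classifying space, and we do not know whether cohomological dimension two would be enough.

\section{1-relator groups}

Minasyan and Osin \cite{mo} reduced the classification of acylindrically hyperbolic 1-relator groups to the case of ascending HNN extensions of free groups. Nyberg-Brodda \cite[Proposition 2.2]{nb}, building on work of Minasyan and Valiunas, showed that every finitely generated subgroup of a 1-relator group is virtually cyclic, GBS, acylindrically hyperbolic, or a strictly ascending HNN extension of a finitely generated non-abelian free group. Theorem \ref{asc} shows that the last alternative can be dropped. We can also read this off from Theorem \ref{dich}.

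\begin{thm}\label{onerel}
A finitely generated subgroup $H$ of a 1-relator group $G$ is exactly one of the following:\\
$\bullet$ finite cyclic or infinite dihedral;\\
$\bullet$ a generalised Baumslag--Solitar group;\\
$\bullet$ acylindrically hyperbolic.
\end{thm}
\begin{proof}
If $G$ is torsion free then its presentation complex is aspherical by \cite{lyn} and $b_2^{(2)}(G)=0$ by \cite{dl}. So $G\in\V$ and Theorem \ref{dich} applies. If $G$ has torsion then we may assume it is finitely generated, and it is word hyperbolic by Newman's spelling theorem \cite{new}. Then $H$ is acylindrically hyperbolic or virtually cyclic. In the latter case it is cyclic or infinite dihedral by \cite[Theorem 5]{ks}.
\end{proof}

Together with Theorem \ref{quoted}\,(ii), this shows that a non-cyclic finitely generated 1-relator group is acylindrically hyperbolic if and only if it commensurates no infinite cyclic subgroup. Likewise, the proof of Theorem \ref{dich} shows that the mapping torus of an injective endomorphism $\phi$ of a finitely generated non-abelian free group is acylindrically hyperbolic if and only if $\phi$ is not an automorphism of finite outer order.

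\end{document}
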